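\documentclass{article}
\usepackage{amsmath,amsfonts,amsthm,amssymb}
\usepackage{a4wide}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{definition}[theorem]{Definition}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newcommand{\R}{\mathbb R}
\newcommand{\eps}{\varepsilon}
\newcommand{\cR}{\mathcal R}
\newcommand{\cM}{\mathcal M}
\newcommand{\cN}{\mathcal N}
\newcommand{\cO}{\mathcal O}
\newcommand{\cL}{\mathcal L}
\newcommand{\cU}{\mathcal U}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\Rm}{\operatorname{Rm}}

\title{Metrics with only hyperbolic closed geodesics\\ on arbitrary closed manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We address the question whether a closed manifold, for instance a simply connected one, can carry a Riemannian metric whose closed geodesics are all hyperbolic. We show that in the class $C^2$ there is no obstruction in any dimension $n\ge2$: such metrics are $C^1$-dense in every smooth conformal class. The main tool is a linear estimate, by which a nondegenerate Jacobi equation of period $\ell$ can be made hyperbolic, without changing its index, by a perturbation of the curvature of size $\ell^{-1/3}$. On the sphere $S^n$ we obtain examples with sectional curvature between $1/4-\eps$ and $9/4+\eps$.

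\medskip\noindent
{\footnotesize\textbf{AMS-Subject Classification}. 53C22, 53C20, 37D40, 34B30.}
\end{abstract}

\tableofcontents

\section{Introduction}

Let $(M,g)$ be a closed Riemannian manifold of dimension $n\ge2$. The linear stability of a closed geodesic $\gamma$ of length $\ell$ is governed by the Jacobi equation
\begin{equation}\label{jacobi}
y''+R(t)y=0,\qquad y(t)\in\R^{n-1},
\end{equation}
where $R(t)$ is the curvature operator along $\gamma$ in a parallel normal frame. Solving \eqref{jacobi} over one period gives the linearized Poincar\'e map, whose eigenvalues are the multipliers of $\gamma$. The geodesic is \emph{nondegenerate} if $1$ is not a multiplier, and \emph{hyperbolic} if no multiplier has modulus one. These notions make sense as soon as $g$ is of class $C^2$, since then the geodesic flow is $C^1$ and the curvature is continuous.

In negative curvature all closed geodesics are hyperbolic. Whether the same can happen on a simply connected manifold is a long-standing question, see the discussions in \cite{CO,C}. It goes back to Poincar\'e \cite{P}, who claimed that every convex surface has a non-hyperbolic simple closed geodesic. An example of Grjuntal' (see \cite{CO}) disproves this claim, but it controls only the simple geodesics. Several results suggest that non-hyperbolic geodesics are hard to avoid. Ballmann, Thorbergsson and Ziller \cite{BTZ} found one on every quarter-pinched sphere, and Contreras and Oliveira \cite{CO} proved that a $C^2$-dense set of metrics on $S^2$ has an elliptic one. Metrics with only hyperbolic closed geodesics appear as a separate case in the theory of Hingston \cite{H} and Rademacher \cite{Ra}, but to our knowledge no example on a simply connected manifold is available in the literature.

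Very recently Shibata \cite{S} settled the analogous question for convex energy levels in $\R^4$, by constructing a strictly convex $C^2$ hypersurface whose closed characteristics are all hyperbolic. Building on the elimination of elliptic orbits of bounded period in \cite{CGH,BH}, he treats the periods in dyadic blocks. In each block he moves the multipliers to $-1$, and he localizes the perturbation with a logarithmic cut-off, so that no new orbit is created in the same block. We use this scheme. In \cite{S} it is applied to area preserving maps of a disc, where there is a single pair of multipliers and the Hamiltonian can be perturbed freely. Here we deal with any number of multipliers, and only the metric is at our disposal.

Our first result shows that neither the topology nor the conformal class gives an obstruction.

\begin{theorem}\label{main}
Let $g$ be a smooth Riemannian metric on a closed manifold $M$ of dimension $n\ge2$. For every $\eps>0$ there exists $f\in C^2(M)$, with $\|f\|_{C^1}<\eps$, such that all closed geodesics of $e^{2f}g$ are hyperbolic.
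\end{theorem}

This follows from a quantitative statement, proved in Section \ref{secmetric}: if the short closed geodesics are already hyperbolic, then the perturbation is small in $C^2$ as well.

\begin{theorem}\label{quant}
There exist $Q_0,C>0$, depending only on $n$, with the following property. Let $g$ be a smooth metric on a closed $n$-manifold, with sectional curvature $|K|\le1$. Assume that all its closed geodesics of length at most $Q$ are hyperbolic, for some $Q\ge Q_0$. Then for every $\eps>0$ there exists $f\in C^2(M)$ such that
\[
\|f\|_{C^1}<\eps,\qquad \|\nabla^2f\|_\infty\le C\,Q^{-1/3},
\]
and all closed geodesics of $e^{2f}g$ are hyperbolic.
\end{theorem}

Two difficulties arise when $n\ge3$. First, the multipliers have to be taken off the unit circle along a path of \emph{nondegenerate} equations, since otherwise the cut-off can create new closed geodesics of about the same length. Adding a multiple of the identity to $R$, which is enough for one pair of multipliers, may now push some of them through $1$. Second, the Poincar\'e map is not controllable to first order by perturbations of $R$ when $R$ has multiple eigenvalues. This is a known obstacle in the proofs of Franks' lemma for geodesic flows. Contreras \cite{C} overcomes it by making the eigenvalues of the curvature distinct, and Lazrag, Rifford and Ruggiero \cite{LRR} by second order control. We need in addition a rate in $\ell$ which is summable over the blocks, with constants depending only on $\sup|R|$.

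We handle the two points separately. In Section \ref{secjac} we show that nondegenerate equations with a given index form a connected set in every order interval. It is then enough to find one hyperbolic equation with the right index. In Section \ref{seclong} we find it at distance $O(\ell^{-1/3})$, using an averaged and quantitative form of Contreras' condition.

We stress that our metrics are only of class $C^2$. The construction gives no H\"older bound on the curvature, and it does not settle the question for $C^\infty$ metrics.

\subsection{The case of the sphere}

The metrics in Theorem \ref{main} may have some negative curvature. On spheres this can be avoided, by treating the short geodesics with perturbations which are not conformal.

\begin{theorem}\label{sphere}
For every $n\ge2$ and $\eps>0$ there exists a $C^2$ metric on $S^n$ whose sectional curvature satisfies
\[
\tfrac14-\eps<K<\tfrac94+\eps
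\]
and whose closed geodesics are all hyperbolic.
\end{theorem}

Hence, for $C^2$ metrics, the quarter pinching in \cite{BTZ} cannot be replaced by $\delta$-pinching with $\delta<1/9$, in any dimension. The proof is given in Section \ref{secsphere}.

\subsection*{Notation}
We set $m=n-1$. For a matrix, $|\cdot|$ is the operator norm. Inequalities between symmetric matrices are meant in the sense of quadratic forms, and scalars are identified with multiples of the identity. Closed geodesics have unit speed, are not necessarily prime, and are identified up to shifts and reversal of time. We write $\Gamma(g,Q)$ for the set of closed geodesics of $g$ of length at most $Q$.

\section{The Jacobi operators}\label{secjac}

Fix $\ell>0$ and $P\in O(m)$. Let $\cR$ be the space of bounded measurable maps from $(0,\ell)$ to the symmetric $m\times m$ matrices, with the $L^\infty$ norm $\|\cdot\|$. For $R\in\cR$, the fundamental solution of \eqref{jacobi} and its monodromy are the symplectic matrices given by
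\[
\Phi'=\begin{pmatrix}0&I\\-R&0\end{pmatrix}\Phi,\quad \Phi(0)=I,\qquad
\cM(R)=\begin{pmatrix}P^{-1}&0\\0&P^{-1}\end{pmatrix}\Phi(\ell).
\]
Let $L_R=-\frac{d^2}{dt^2}-R$, with boundary conditions $y(\ell)=Py(0)$, $y'(\ell)=Py'(0)$. This operator is self-adjoint, and $\ker L_R\simeq\ker(\cM(R)-I)$. We denote its eigenvalues by $\lambda_1(R)\le\lambda_2(R)\le\dots$, and we put $\lambda_0=-\infty$.

\begin{definition}
The eigenvalues of $\cM(R)$ are the multipliers of $R$, and $R$ is hyperbolic if none of them has modulus one. For $\mu\ge0$, the set of nondegenerate elements of index $\mu$ is
\[
\cN_\mu=\{R\in\cR:\ \lambda_\mu(R)<0<\lambda_{\mu+1}(R)\}.
\]
\end{definition}

If $R$ is the curvature operator of a closed geodesic and $P$ is its normal holonomy, then $\cM(R)$ is the linearized Poincar\'e map. We will use two standard facts.
\begin{itemize}
\item[(P1)] If $R'\ge R+a$ with $a\in\R$, then $\lambda_j(R')\le\lambda_j(R)-a$.
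\item[(P2)] The map $\cM$ is smooth on $\cR$. Both $\cM$ and the $\lambda_j$ are continuous along weak-$*$ convergent sequences, also jointly with $P$ and, after rescaling the interval, with $\ell$.
\end{itemize}
The first comes from the min-max principle. The second follows from the integral form of the equation and from the compact embedding of $H^1$ in $C^0$.

We begin with a version of the von Neumann--Wigner non-crossing rule. Let
\[
\Sigma=\{R\in\cR:\ \dim\ker L_R\ge2\}.
\]

\begin{lemma}\label{codim}
Let $\mathcal T\subset\cR$ be the convex hull of finitely many points. There exist a finite dimensional subspace $V\supset\mathcal T$ and a neighborhood $W$ of $\mathcal T$ in $V$ such that $\Sigma\cap W$ is covered by countably many submanifolds of $V$ of codimension three.
\end{lemma}

\begin{proof}
Let $u,v$ be linearly independent real solutions of \eqref{jacobi}. We claim that the functionals
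\begin{equation}\label{three}
B\mapsto\int_0^\ell\langle Bu,u\rangle,\qquad B\mapsto\int_0^\ell\langle Bu,v\rangle,\qquad B\mapsto\int_0^\ell\langle Bv,v\rangle
\end{equation}
are independent on $\cR$. If not, after a change of basis in the span of $u,v$ we have $uu^T+e\,vv^T\equiv0$ with $e\in\{0,1,-1\}$. For $e\ne-1$ this gives $u\equiv0$. For $e=-1$ it gives $u=\pm v$ on some interval, and hence everywhere. This proves the claim.

Independence is an open condition, and the set of planes of initial data is compact. So we can choose $V$ and $W$ such that the functionals \eqref{three} are independent on $V$, for all $R\in W$ and all such pairs $u,v$.

Let $R_*\in\Sigma\cap W$, let $k=\dim\ker L_{R_*}$, and take independent $u_1,u_2$ in this kernel. For $R$ near $R_*$, let $\Pi(R)$ be the spectral projection of $L_R$ on its $k$ eigenvalues close to $0$, and set $F_{ab}(R)=\langle L_R\Pi(R)u_a,u_b\rangle_{L^2}$. These functions are smooth, they vanish when $\dim\ker L_R=k$, and
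\[
dF_{ab}(R_*)B=-\int_0^\ell\langle Bu_a,u_b\rangle.
\]
So near $R_*$ the set $\{R\in W:\dim\ker L_R=k\}$ lies in the codimension three submanifold $\{F_{11}=F_{12}=F_{22}=0\}$. For each $k$, countably many such neighborhoods cover this set.
\end{proof}

Given $R^-,R^+\in\cR$, we consider the open convex set
\[
\cO(R^-,R^+)=\{R\in\cR:\ R^-+a\le R\le R^+-a\ \text{ for some }a>0\}.
\]

\begin{proposition}\label{connected}
For every $\mu\ge0$, the set $\cO(R^-,R^+)\cap\cN_\mu$ is path connected.
\end{proposition}

\begin{proof}
Let $R_0,R_1$ belong to this set. By (P1),
\begin{equation}\label{ends}
\lambda_{\mu+1}(R^-)>0>\lambda_\mu(R^+).
\end{equation}
Apply Lemma \ref{codim} to the convex hull of $R_0,R_1,R^-,R^+$. For $R\in V$ and $|\sigma|<1$, set
\[
R^\sigma=(1-|\sigma|)R+|\sigma|R^{\pm},
\]
where $\pm$ is the sign of $\sigma$. Let $U\subset V\cap\cO(R^-,R^+)$ be a convex open neighborhood of the segment $[R_0,R_1]$, so small that $R^\sigma\in W$ for all $R\in U$ and all $\sigma$.

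Let $Z$ be the set of $R\in U$ such that $R^\sigma\in\Sigma$ for some $\sigma$. It is contained in a locally Lipschitz image of $(\Sigma\cap W)\times(-1,1)$, so its Hausdorff dimension is at most $\dim V-2$. Since $\cN_\mu$ is open, we may move $R_0,R_1$ slightly and assume that they are not in $Z$. The cones over $Z$ with vertices $R_0$ and $R_1$ have measure zero. Hence $R_0$ and $R_1$ are joined by a broken line $(R_s)_{s\in[0,1]}$ in $U\setminus Z$.

For fixed $s$, the eigenvalues $\lambda_\mu(R_s^\sigma)\le\lambda_{\mu+1}(R_s^\sigma)$ are strictly decreasing in $\sigma$, and they do not vanish simultaneously. Together with \eqref{ends}, this shows that $I_s=\{\sigma:R_s^\sigma\in\cN_\mu\}$ is a nonempty interval. The condition $\sigma\in I_s$ is open in $(s,\sigma)$, and $0\in I_0\cap I_1$. A partition of unity gives a continuous choice $\sigma(s)\in I_s$ with $\sigma(0)=\sigma(1)=0$. Then $s\mapsto R_s^{\sigma(s)}$ is the required path.
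\end{proof}

\section{Long Jacobi operators}\label{seclong}

This section is devoted to the following estimate.

\begin{theorem}\label{linear}
There exist $\ell_0\ge1$ and $C_0>0$, depending only on $m$, such that the following holds for all $\ell\ge\ell_0$, $P\in O(m)$ and $\mu\ge0$. If $R\in\cN_\mu$ and $\|R\|\le2$, then there is a hyperbolic $R'\in\cN_\mu$ with $\|R'-R\|<C_0\ell^{-1/3}$.
\end{theorem}

We split $[0,\ell]$ into $\lfloor\ell\rfloor$ intervals $I_k$ of equal length, which lies in $[1,2]$. We fix a nonnegative $\phi\in C_c^\infty(0,1)$ with integral one, and we let $\phi_k$ be its affine copy on $I_k$, again normalized to have integral one.

\begin{definition}
Let $0<\delta\le1$. We say that $R\in\cR$ is $\delta$-separated if $\|R\|\le3$ and, for each $k$, the $m$ eigenvalues of $\bar R_k=\int\phi_kR$ are at mutual distance at least $\delta$.
\end{definition}

The first lemma is an observability inequality for the conjugation action of $\Phi$.

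\begin{lemma}\label{obs}
There is $c_0=c_0(m)>0$ with the following property. Let $R$ be $\delta$-separated, let $X\in\mathfrak{sp}(2m,\R)$, and let $b(t)$ be the upper right block of $X(t)=\Phi(t)X\Phi(t)^{-1}$. Then
\[
\int_0^\ell|b(t)|\,dt\ge c_0\,\delta^2\int_0^\ell|X(t)|\,dt.
\]
\end{lemma}

\begin{proof}
It suffices to prove the inequality on a single interval $I=I_k$. All constants in the proof depend only on $m$. We normalize $\int_I|X(t)|=1$, so that $\sup_I|X(t)|\le C$ by Gronwall's lemma, and we put $\beta=\int_I|b|\le1$. Write
\[
X(t)=\begin{pmatrix}s+w&b\\ c&-s+w\end{pmatrix},
\]
with $s,b,c$ symmetric and $w$ antisymmetric. The equation for $\Phi$ gives
\begin{equation}\label{blocks}
b'=-2s,\qquad s'=c+\tfrac12(bR+Rb),\qquad w'=\tfrac12[b,R],\qquad c'=-(Rs+sR)-[R,w].
\end{equation}
In particular $|b''|\le C$. We use the interpolation inequality
\[
\|b'\|_{L^1(I)}\le C\big(h^{-1}\|b\|_{L^1(I)}+h\|b''\|_{L^1(I)}\big),\qquad 0<h\le1.
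\]
Optimizing in $h$ we get $\int_I|s|\le C\sqrt\beta$. Integrating the second equation in \eqref{blocks} against $\phi_k$ and $\phi_k'$, we find
\begin{equation}\label{moments}
\Big|\int\phi_kc\Big|+\Big|\int\phi_kc'\Big|\le C\sqrt\beta.
\end{equation}
The fourth equation then yields $|\int\phi_k[R,w]|\le C\sqrt\beta$. By the third, the oscillation of $w$ on $I$ is at most $C\beta$. Therefore
\[
\big|[\bar R_k,w(t)]\big|\le C\sqrt\beta\qquad\text{for all }t\in I.
\]
In an orthonormal eigenbasis of $\bar R_k$ the matrix $w$ has zero diagonal, and the commutator multiplies each other entry by a difference of eigenvalues. So $\sup_I|w|\le C\sqrt\beta/\delta$. The fourth equation now gives $\int_I|c'|\le C\sqrt\beta/\delta$, and by \eqref{moments} also $\sup_I|c|\le C\sqrt\beta/\delta$. Summing up, $1=\int_I|X(t)|\le C\sqrt\beta/\delta$.
\end{proof}

By duality, one pair of multipliers can be rotated at a cost of order $1/(\delta^2\ell)$, while all the others stay fixed. Set
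\[
\kappa=\frac4{c_0\delta^2\ell}.
\]

\begin{lemma}\label{control}
Let $R$ be $\delta$-separated.
\begin{itemize}
\item[(i)] The map $\cM:\cR\to Sp(2m,\R)$ is a submersion at $R$.
\item[(ii)] Assume that the multipliers of $R$ are simple, and that $e^{\pm i\theta}$ are among them. For all small $\tau>0$ there is $R_\tau$, with $\|R_\tau-R\|\le\kappa\tau$, whose multipliers are those of $R$ with $e^{\pm i\theta}$ replaced by $e^{\pm i(\theta+\tau)}$.
\end{itemize}
\end{lemma}

\begin{proof}
By variation of constants,
\[
\cM^{-1}d\cM(B)=\int_0^\ell\Phi^{-1}\begin{pmatrix}0&0\\-B&0\end{pmatrix}\Phi\,dt.
\]
Hence, with the notation of Lemma \ref{obs},
\begin{equation}\label{dual}
\tr\big(X\,\cM^{-1}d\cM(B)\big)=-\int_0^\ell\tr\big(b(t)B(t)\big)\,dt.
\end{equation}
If this vanishes for all $B$, then $b\equiv0$ and so $X=0$. Since the trace form is nondegenerate on $\mathfrak{sp}(2m,\R)$, we obtain (i).

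For (ii), let $\mathfrak c$ be the real vector space of complex tuples $(x_z)$, indexed by the multipliers $z$ of $R$, such that $x_{1/z}=-x_z$ and $x_{\bar z}=\overline{x_z}$. The form $\sum_zx_zy_z$ is real and nondegenerate on $\mathfrak c$. For $R'$ near $R$, let $z(R')$ be the multiplier close to $z$. Then
\[
\cL(R')=\big(\log(z(R')/z)\big)_z
\]
is a smooth map with values in $\mathfrak c$. The components of $d\cL(B)$ are the diagonal entries of $\cM^{-1}d\cM(B)$ in an eigenbasis of $\cM(R)$.

Given $x\in\mathfrak c$, let $X$ act as $x_z$ on the eigenline of $z$. Then $X\in\mathfrak{sp}(2m,\R)$. The norm of a matrix dominates its spectral radius, so $|X(t)|\ge\max_z|x_z|$ for all $t$. By \eqref{dual} and Lemma \ref{obs},
\[
\sup_{\|B\|\le1}\ \sum_zx_z\,d\cL(B)_z\ \ge\ \int_0^\ell|b|\ \ge\ c_0\delta^2\ell\,\max_z|x_z|.
\]
By the separation theorem, the image of the unit ball under $d\cL$ contains every $y\in\mathfrak c$ with $\sum_z|y_z|<c_0\delta^2\ell$. In particular $\cL$ is a submersion at $R$. Let $y$ have entries $\pm i$ at $e^{\pm i\theta}$ and $0$ elsewhere. There is $B$ with $d\cL(B)=y$ and $\|B\|\le\frac34\kappa$. The implicit function theorem provides a curve $R_\tau=R+\tau B+o(\tau)$ with $\cL(R_\tau)=\tau y$.
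\end{proof}

\begin{proof}[Proof of Theorem \ref{linear}]
We take $\delta=C_1\ell^{-1/3}$ with $C_1^3=16\pi m/c_0$, so that
\begin{equation}\label{budget}
m\pi\kappa=\delta/4.
\end{equation}
We choose $\ell_0\ge1$ such that $9m\delta\le1$ for $\ell\ge\ell_0$.

\smallskip
{\it Step 1: separating the eigenvalues, with the same index.}
On each $I_k$, let $D$ be the constant matrix which adds $3j\delta$ to the $j$-th smallest eigenvalue of $\bar R_k$, in an orthonormal eigenbasis. Then $\|D\|\le3m\delta$, and $R+D$ is $3\delta$-separated. Apply Lemma \ref{codim} to the segment with endpoints $R+D\pm4m\delta$. The union of the lines through $\Sigma\cap W$ parallel to this segment has measure zero in $V$. So there is $R''$, with $\|R''-R-D\|<\delta/4$, such that $R''+\sigma\notin\Sigma$ for all $|\sigma|\le4m\delta$. Since $\|R''-R\|<4m\delta$, (P1) gives
\[
\lambda_{\mu+1}(R''-4m\delta)>0>\lambda_\mu(R''+4m\delta).
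\]
The two eigenvalues do not vanish simultaneously on the segment. Hence $R_*=R''+\sigma$ belongs to $\cN_\mu$ for some $|\sigma|\le4m\delta$. We have $\|R_*-R\|\le8m\delta$. A scalar shift does not change the gaps between eigenvalues, so every element of the ball
\[
\mathcal B=\{S\in\cR:\ \|S-R_*\|\le\delta/2\}
\]
is $\delta$-separated.

\smallskip
{\it Step 2: removing one pair of multipliers from the circle.}
Let $S\in\cN_\mu$ have simple multipliers, some of modulus one, and assume that the closed ball of radius $\pi\kappa$ around $S$ lies in $\mathcal B$. The multipliers $\pm1$ have even multiplicity, so they do not occur. Among the pairs $e^{\pm i\theta}$, $0<\theta<\pi$, we pick the one with the largest $\theta$. Let $E$ be the set of $\tau\in[0,\pi-\theta]$ for which there is $S_\tau\in\cN_\mu$, with $\|S_\tau-S\|\le\kappa\tau$, whose multipliers are those of $S$ with $e^{\pm i\theta}$ replaced by $e^{\pm i(\theta+\tau)}$.

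The set $E$ contains $0$, and it is closed. Indeed, by (P2) a weak-$*$ limit of the $S_\tau$ has the prescribed multipliers. It is therefore nondegenerate, and by (P2) again its index is $\mu$. If $\tau\in E$ and $\tau<\pi-\theta$, then the multipliers of $S_\tau$ are simple by the choice of $\theta$, and Lemma \ref{control}(ii) shows that $\tau\neq\max E$. Thus $\pi-\theta\in E$.

The multiplier $-1$ of $S_{\pi-\theta}$ has algebraic multiplicity two. Its generalized eigenspace is a symplectic plane, with an invariant symplectic complement. The corresponding block is a matrix in $SL(2,\R)$ with trace $-2$, so it is a limit of matrices in $SL(2,\R)$ with trace less than $-2$. By Lemma \ref{control}(i), such a change of the block is realized by an arbitrarily small perturbation of $S_{\pi-\theta}$. We have found $S'\in\cN_\mu$ with $\|S'-S\|\le\pi\kappa$, with simple multipliers, and with one pair fewer on the unit circle.

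\smallskip
{\it Step 3: conclusion.}
Matrices with simple spectrum are dense in $Sp(2m,\R)$. By Lemma \ref{control}(i), there is $S\in\cN_\mu$ with simple multipliers and $\|S-R_*\|<\delta/4$. We apply Step 2 at most $m$ times, which by \eqref{budget} never leads outside $\mathcal B$. The result is a hyperbolic $R'\in\cN_\mu$ with $\|R'-R\|<9m\delta$. So we may take $C_0=9mC_1$.
\end{proof}

\section{Perturbations of the metric}\label{secmetric}

In this section we prove Theorems \ref{quant} and \ref{main}. We repeatedly use the following compactness property.
\begin{itemize}
\item[(C)] Let $g_k,g$ be $C^2$ metrics with $g_k\to g$ in $C^1$, and let $c_k\in\Gamma(g_k,Q)$. Then a subsequence of $c_k$ converges in $C^1$, together with the lengths, to an element of $\Gamma(g,Q)$.
\end{itemize}
This follows from the Ascoli--Arzel\`a theorem. The lengths stay away from zero because the accelerations are bounded in charts. In particular, $\Gamma(g,Q)$ is finite if all its elements are nondegenerate. Recall also that a prime closed geodesic has finitely many self-intersections, and meets any other prime closed geodesic at finitely many points.

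Along a closed geodesic $\gamma$ of a smooth metric we use Fermi coordinates $(t,x)\in[0,\ell]\times\R^m$, in which
\[
g_{00}=1-\langle R(t)x,x\rangle+O(|x|^3),\qquad g_{0i}=O(|x|^2),\qquad g_{ij}=\delta_{ij}+O(|x|^2).
\]

The first lemma is a simple case of the bumpy metric theorem, see \cite{A,RR}. We include the proof because we need to control the support.

\begin{lemma}\label{bumpy}
Let $g$ be smooth, and let all elements of $\Gamma(g,Q)$ be hyperbolic. There are arbitrarily $C^\infty$-small functions $f$, vanishing near the geodesics in $\Gamma(g,Q)$, such that $g'=e^{2f}g$ satisfies $\Gamma(g',Q)=\Gamma(g,Q)$ and all elements of $\Gamma(g',\frac32Q)$ are nondegenerate.
\end{lemma}

\begin{proof}
Let $\mathcal K$ be the compact set of degenerate elements of $\Gamma(g,\frac32Q)$. A non-prime element of $\Gamma(g,\frac32Q)$ covers an element of $\Gamma(g,Q)$, so it is hyperbolic. Hence each $\gamma\in\mathcal K$ is prime and longer than $Q$. Choose a closed interval $J\subset(0,\ell)$ on which $\gamma$ has no self-intersection points and meets no element of $\Gamma(g,Q)$.

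Let $f$ be supported near $\gamma(J)$ and equal to $\langle F(t),x\rangle$ for small $|x|$, where $F$ is supported in the interior of $J$. Consider the geodesic of $e^{2af}g$ with the same initial data as $\gamma$. Its normal variation at $a=0$ solves $y''+Ry=F$, $y(0)=y'(0)=0$. Taking for $y$ a Jacobi field multiplied by a cut-off function, we see that $(y(\ell),y'(\ell))$ can be prescribed by the choice of $F$.

By compactness there are functions $f_1,\dots,f_p$ of this kind, and finitely many local return maps $\mathcal P_a$ for the metrics $g_a=e^{2\sum a_if_i}g$, with the following properties. The domains of the return maps, which are transversals in the bundle of tangent directions, cover $\mathcal K$. On each of them $(z,a)\mapsto\mathcal P_a(z)-z$ is a submersion for small $a$. By Sard's theorem, for almost every small $a$ all the fixed points of these maps are nondegenerate. By (C), any other element of $\Gamma(g_a,\frac32Q)$ is close to a nondegenerate closed geodesic of $g$, so it is nondegenerate too. Finally, the $f_i$ vanish on a fixed neighborhood of the geodesics in $\Gamma(g,Q)$, and (C) gives $\Gamma(g_a,Q)=\Gamma(g,Q)$ for small $a$.
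\end{proof}

For the next two lemmas we assume that $g$ is smooth, that all elements of $\Gamma(g,L)$ are nondegenerate, and that $\gamma\in\Gamma(g,L)$ is prime, of length $\ell>L/2$. We denote by $R$ and $\mu$ its curvature operator and its index. A finite union $J\subset(0,\ell)$ of closed intervals is called \emph{free} if $\gamma(J)$ contains no self-intersection point of $\gamma$ and meets no other element of $\Gamma(g,L)$. Free sets exist with measure arbitrarily close to $\ell$.

\begin{lemma}\label{path}
Let $R^\pm$ be continuous on $[0,\ell]$. Assume that $\cO=\cO(R^-,R^+)$ contains $R$ and a hyperbolic element of $\cN_\mu$. Then there are a free set $J$ and symmetric matrices $B_u(t)$, smooth in $(u,t)\in[0,1]\times[0,\ell]$ and supported in a fixed compact subset of the interior of $J$, such that
\[
B_0=0,\qquad R+B_u\in\cO\cap\cN_\mu\ \text{ for all }u,\qquad R+B_1\ \text{ is hyperbolic}.
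\]
\end{lemma}

\begin{proof}
Proposition \ref{connected} gives a path $R+\hat B_u$ with the last three properties. Since $\cO\cap\cN_\mu$ is open, we may take it polygonal, and we parametrize it smoothly. We mollify $\hat B_u$ in $t$, and multiply it by a cut-off function $0\le\zeta\le1$ supported in the interior of a free set. As $R$ and $R^\pm$ are uniformly continuous and $\cO$ is convex, the new path still lies in $\cO$. It can be made arbitrarily close to the old one in $L^1$, uniformly in $u$, and we conclude by (P2).
\end{proof}

We now turn a path of Jacobi operators into a single metric. Let $J$ be free. We call \emph{deformation along $\gamma$} a smooth family of metrics $g_u$, $u\in[0,1]$, on a tube $\{t\in J,\ |x|<r\}$, such that
\[
g_0=g,\qquad g_u=g\ \text{ for $t$ near }\partial J,\qquad g_u-g=O(|x|^2).
\]
Then $\gamma$ is a geodesic of each $g_u$, with the same length and holonomy. Its curvature operator $R_u$ is determined by $(g_u)_{00}=1-\langle R_u(t)x,x\rangle+O(|x|^3)$. Fix a smooth $\chi:\R\to[0,1]$, equal to $0$ on $(-\infty,1]$ and to $1$ on $[2,\infty)$. For large $k$ we define
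\begin{equation}\label{cut}
u_k(r)=\chi\Big(-\frac{\log r}k\Big),\qquad \tilde g_k(t,x)=g_{u_k(|x|)}(t,x),
\end{equation}
and we set $\tilde g_k=g$ outside the tube. This is a smooth metric, equal to $g_1$ for $|x|\le e^{-2k}$ and to $g$ for $|x|\ge e^{-k}$. Such cut-offs are used for curvature inequalities by B\"ar and Hanke \cite{BaH}, after Gromov. Part (ii) below adapts \cite[Lemma 3.2]{S} to a cut-off which depends on the position only.

\begin{lemma}\label{cutoff}
\begin{itemize}
\item[(i)] We have $\tilde g_k\to g$ in $C^1$. At each point $(t,x)$ of the tube, the $2$-jet of $\tilde g_k$ differs by $O(1/k)$ from the $2$-jet of $g_u$, with $u$ frozen at $u_k(|x|)$.
\item[(ii)] If $R_u$ is nondegenerate for all $u\in[0,1]$, then $\Gamma(\tilde g_k,L)=\Gamma(g,L)$ for large $k$.
\end{itemize}
\end{lemma}

\begin{proof}
We have $r|u_k'(r)|+r^2|u_k''(r)|\le C/k$, and all the $u$-derivatives of $g_u$ vanish to second order at $x=0$. This gives (i).

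For large $k$, the metric is unchanged near the elements of $\Gamma(g,L)$ other than $\gamma$. So $\Gamma(g,L)\subset\Gamma(\tilde g_k,L)$. Suppose that $c_k\in\Gamma(\tilde g_k,L)\setminus\Gamma(g,L)$ along a subsequence. By (C) we may assume $c_k\to c\in\Gamma(g,L)$. If $c\ne\gamma$, then $c$ avoids $\gamma(J)$, and $c_k$ is a geodesic of $g$ for large $k$, a contradiction.

So $c=\gamma$, and $c_k$ is the graph of a function $x_k(t)\not\equiv0$ with $x_k(\ell)=Px_k(0)$ and $x_k'(\ell)=Px_k'(0)$. Put $\rho_k=\max(|x_k|+|x_k'|)$, which tends to $0$. The Christoffel symbols of $\tilde g_k$ are $O(|x|)$, uniformly in $k$, and
\[
\Gamma^i_{00}=-\tfrac12\partial_i(\tilde g_k)_{00}+O(|x|^2)=\big(R_{u_k(|x|)}(t)\,x\big)_i+O\big(|x|^2+|x|/k\big).
\]
The equation for geodesic graphs, $x_i''=-\Gamma^i_{ab}z_a'z_b'+x_i'\,\Gamma^0_{ab}z_a'z_b'$ with $z=(t,x)$, thus reads
\[
x_k''+R_{u_k(|x_k|)}(t)\,x_k=O\big(\rho_k^2+\rho_k/k\big).
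\]
Moreover, for $0<|x|\le\rho_k$,
\[
\big|u_k(|x|)-u_k(\rho_k)\big|\,|x|\le\frac Ck\,|x|\log\frac{\rho_k}{|x|}\le\frac{C\rho_k}k.
\]
Therefore $y_k=x_k/\rho_k$ satisfies $y_k''+R_{u_k(\rho_k)}y_k\to0$ uniformly. Along a subsequence, $u_k(\rho_k)\to u\in[0,1]$, and $y_k$ converges in $C^1$ to a nonzero element of $\ker L_{R_u}$. This contradicts the nondegeneracy of $R_u$.
\end{proof}

These lemmas give the inductive step.

\begin{proposition}\label{step}
Let $g$ be smooth with $|K|<2$, let $Q\ge\ell_0$, and let all elements of $\Gamma(g,Q)$ be hyperbolic. There are smooth functions $f$, arbitrarily small in $C^1$ and vanishing near the geodesics in $\Gamma(g,Q)$, such that $\|\nabla^2f\|_\infty\le2C_0Q^{-1/3}$ and, for $g'=e^{2f}g$,
\[
\Gamma(g',Q)=\Gamma(g,Q),\qquad\text{all elements of }\Gamma(g',\tfrac32Q)\text{ are hyperbolic}.
\]
\end{proposition}

\begin{proof}
Let $L=\frac32Q$. After the $C^\infty$-small change of Lemma \ref{bumpy}, we may assume that $\Gamma(g,L)$ is finite and consists of nondegenerate geodesics. A non-hyperbolic $\gamma\in\Gamma(g,L)$ is prime and longer than $Q$. By Theorem \ref{linear}, Lemma \ref{path} applies to $\gamma$ with $R^\pm=R\pm C_0Q^{-1/3}$. The deformation
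\[
g_u=e^{-\langle B_u(t)x,x\rangle}g
\]
has $R_u=R+B_u$. The metric \eqref{cut} is $e^{2f}g$, with $f=-\frac12\langle B_{u_k(|x|)}(t)x,x\rangle$. As $k\to\infty$ we have $f\to0$ in $C^1$, and $\|\nabla^2f\|_\infty\le\sup_u\|B_u\|+O(1/k)$.

By Lemma \ref{cutoff}, for large $k$ the set $\Gamma(\cdot,L)$ is unchanged, and so are the lengths. The geodesic $\gamma$ has become hyperbolic, and the metric is unchanged near the other elements. We repeat this for each of the finitely many non-hyperbolic geodesics. The supports can be taken disjoint, so the bounds on the Hessians do not add up.
\end{proof}

\begin{proof}[Proof of Theorem \ref{quant}]
We choose $Q_0\ge\ell_0$ with $48\,C_0Q_0^{-1/3}\le\frac12$, and we may assume that $\eps$ is small. All norms refer to $g$.

\smallskip
{\it Step 1: the iteration.}
Let $Q_j=(3/2)^jQ$ for $j\ge1$, and in this proof write $Q_0$ for $Q$. Starting from $g_0=g$, we apply Proposition \ref{step} to $(g_j,Q_j)$ and obtain $g_{j+1}=e^{2f_j}g_j$. We take the norms $\|f_j\|_{C^1}$ so small that their sum is less than $\eps$, and that $\|\nabla^2f_j\|_\infty\le3C_0Q_j^{-1/3}$. Then every partial sum $F$ of $\sum f_j$ satisfies
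\[
\|\nabla^2F\|_\infty\le3C_0Q^{-1/3}\sum_{j\ge0}(2/3)^{j/3}\le24\,C_0Q^{-1/3}.
\]
For $g$-orthonormal $v,w$, the sectional curvature of $e^{2F}g$ is
\[
e^{-2F}\big(K(v,w)-\nabla^2F(v,v)-\nabla^2F(w,w)+dF(v)^2+dF(w)^2-|dF|^2\big).
\]
Its modulus is less than $2$, so the iteration can always be continued.

We impose one more smallness condition. By (C), for each $j\ge1$ there is $\theta_j>0$ with the following property. If $h\in C^2(M)$ and $\|h\|_{C^1}<\theta_j$, then each element of $\Gamma(e^{2h}g_j,Q_j)$ is within $1/j$ of an element of $\Gamma(g_j,Q_j)$, in initial velocity and in length. The number $\theta_j$ is known before $f_j$ is chosen, so we can require
\begin{equation}\label{tail}
\sum_{i\ge j}\|f_i\|_{C^1}<\theta_j\qquad\text{for all }j\ge1.
\end{equation}
The series $f=\sum f_j$ converges in $C^2$, and $f$ satisfies the stated bounds.

\smallskip
{\it Step 2: the closed geodesics of the limit.}
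Let $g_\infty=e^{2f}g$. For $j\ge i$ we have $\Gamma(g_j,Q_i)=\Gamma(g_i,Q_i)$, and $f_j$ vanishes near the geodesics in this finite set. So $g_\infty$ and $g_i$ have the same $2$-jet along each of them. They are therefore hyperbolic closed geodesics of $g_\infty$.

Now let $c$ be any closed geodesic of $g_\infty$, and choose $i$ such that its length is less than $Q_i-1$. By \eqref{tail}, for every $j>i$ the geodesic $c$ is within $1/j$ of an element of $\Gamma(g_j,Q_i)=\Gamma(g_i,Q_i)$. Letting $j\to\infty$, we find that $c$ has the same initial velocity and length as an element of $\Gamma(g_i,Q_i)$. Geodesics of a $C^2$ metric are determined by their initial velocity. Hence $c$ is that element, and it is hyperbolic.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
After multiplying $g$ by a large constant, we have $|K|\le1$ and $\Gamma(g,Q_0)=\emptyset$, where $Q_0$ is the constant of Theorem \ref{quant}. That theorem then applies.
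\end{proof}

\section{The case of the sphere}\label{secsphere}

In view of Theorem \ref{quant}, it is enough to make the closed geodesics of any bounded length hyperbolic, with curvature bounds which do not depend on that length. We fix a small $\eps>0$ and an integer $N\ge1$, and we set $L_N=(2N+1)\pi$.

\subsection{Comparison functions}

For integers $1\le q\le N$ and $q\le j\le3q$, and for $\sigma\in\{0,\pm\frac14\}$, consider
\[
\rho^q_{j,\sigma}(t)=\Big(\frac j{2q}\Big)^2+\eta\Big(\cos\frac{jt}q+\sigma\Big),\qquad t\in[0,2\pi q].
\]

\begin{lemma}\label{mathieu}
For small $\eta>0$, each $\rho^q_{j,\sigma}$ is hyperbolic and has index $j$, as a scalar Jacobi operator with $\ell=2\pi q$ and $P=1$.
\end{lemma}

\begin{proof}
Let $\omega=j/(2q)$. The function $\rho=\rho^q_{j,\sigma}$ has period $\pi/\omega$, and $[0,2\pi q]$ consists of $j$ periods. For $\eta=0$, the lowest antiperiodic eigenvalue of $-\frac{d^2}{dt^2}-\rho$ on one period is $0$, with eigenfunctions $\cos\omega t$ and $\sin\omega t$. For small $\eta>0$ it splits into $-\eta(\sigma\pm\frac12)+O(\eta^2)$. These two numbers have opposite signs, so $0$ lies in the first spectral gap. By Floquet theory \cite{E}, the equation is hyperbolic, and the first band contains exactly $j$ eigenvalues of the periodic problem on $j$ periods.
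\end{proof}

On $S^n\subset\R^{n+1}$ we define $\psi(p)=(p_0+\dots+p_n)/\sqrt2$ and
\[
r^-=\tfrac14+\eta\big(\psi-\tfrac14\big),\qquad r^+=\tfrac94+\eta\big(4\psi^3-3\psi+\tfrac14\big).
\]
Each coordinate great circle has an arclength parameter $t$ for which $\psi=\cos t$. Along its $q$-th iterate we have $r^-=\rho^q_{q,-1/4}$ and $r^+=\rho^q_{3q,1/4}$. We fix $\eta$ so small that Lemma \ref{mathieu} holds, and that
\begin{equation}\label{order}
\tfrac14-\eps<r^-<1<r^+<\tfrac94+\eps,\qquad
\rho^q_{q,-1/4}<\rho^q_{j,0}<\rho^q_{3q,1/4}\quad\text{for all }q,j\text{ as above}.
\end{equation}

\subsection{A class of metrics close to an ellipsoid}

Let $g_*$ be the metric of the ellipsoid $\sum p_i^2/a_i^2=1$, pulled back to $S^n$ by the diagonal linear map. We take the $a_i$ distinct and close to $1$. By a theorem of Morse \cite{M}, $\Gamma(g_*,L_N)$ then consists of iterates of the coordinate circles.

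We recall the argument. Along a geodesic, $p_i''+a_i^{-2}\nu(t)p_i=0$, where $\nu$ does not depend on $i$ and is uniformly close to $1$. If the geodesic is closed and its length is at most $L_N$, then all its nonzero coordinates have the same number of zeros, by Sturm comparison. They are eigenfunctions of one periodic Sturm--Liouville problem, with distinct eigenvalues $a_i^{-2}$. So there are at most two of them.

Let $\cU$ be the set of smooth metrics in a small open $C^1$-neighborhood of $g_*$ such that
\begin{equation}\label{pinch}
r^-(p)<K(\pi)<r^+(p)\qquad\text{for all $p\in S^n$ and all planes }\pi\subset T_pS^n.
\end{equation}

\begin{lemma}\label{target}
If the $a_i$ are close enough to $1$ and the neighborhood is small enough, then $g_*\in\cU$ and the following holds. Let $g\in\cU$, and let $\gamma\in\Gamma(g,L_N)$ be nondegenerate, of index $\mu$. Then $\cO(r^-\circ\gamma,r^+\circ\gamma)$ contains a hyperbolic element of $\cN_\mu$.
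\end{lemma}

\begin{proof}
By (C), $\gamma$ is $C^1$-close to the $q$-th iterate of a coordinate circle, for some $q\le N$. We choose its initial point accordingly. Its length $\ell$ is close to $2\pi q$. Its holonomy is close to the identity, because $g$ is $C^1$-close to the round metric.

There are finitely many functions $\rho^q_{j,\sigma}$, and they were fixed before $g_*$. So by Lemma \ref{mathieu} and (P2), the operators $r^-\circ\gamma$ and $r^+\circ\gamma$ are hyperbolic, with indices $mq$ and $3mq$. By \eqref{pinch} and (P1), we get $mq\le\mu\le3mq$. Write $\mu=j_1+\dots+j_m$ with $q\le j_i\le3q$, and consider
\[
\operatorname{diag}\big(\rho^q_{j_1,0},\dots,\rho^q_{j_m,0}\big)(2\pi qt/\ell).
\]
For the same reason, this operator is hyperbolic and has index $\mu$. By \eqref{order}, it belongs to $\cO(r^-\circ\gamma,r^+\circ\gamma)$.
\end{proof}

\subsection{Perturbations which preserve the pinching}

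\begin{proposition}\label{steppinched}
Let $g\in\cU$, let $\frac32Q\le L_N$, and let all elements of $\Gamma(g,Q)$ be hyperbolic. Then there is $g'\in\cU$ such that all elements of $\Gamma(g',\frac32Q)$ are hyperbolic.
\end{proposition}

\begin{proof}
As in Proposition \ref{step}, we may assume that all elements of $\Gamma(g,\frac32Q)$ are nondegenerate, and treat one non-hyperbolic geodesic $\gamma$ at a time. By Lemma \ref{target}, Lemma \ref{path} applies with $R^\pm=r^\pm\circ\gamma$ and gives $J$ and $B_u$.

\smallskip
{\it Step 1: a path of curvature tensors.}
Let $\Rm(t)$ be the curvature tensor along $\gamma$ in the parallel frame $e_0=\dot\gamma,e_1,\dots,e_m$. Our convention is that $\Rm(v,w,v,w)$ is the sectional curvature, for orthonormal $v,w$. For a symmetric matrix $S$, let $T(S)$ be the algebraic curvature tensor with
\[
T_{0i0j}=S_{ij},\qquad T_{0ijk}=0,\qquad T_{ijkl}=\delta_{ik}\delta_{jl}-\delta_{il}\delta_{jk}\qquad(i,j,k,l\ge1).
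\]
Every plane has an orthonormal basis $\cos\alpha\,e_0+\sin\alpha\,v,\ w$, with $v,w$ orthonormal and orthogonal to $e_0$. Its curvature for $T(S)$ is $\cos^2\alpha\,\langle Sw,w\rangle+\sin^2\alpha$. Hence $T(S)$ satisfies \eqref{pinch} whenever $r^-<S<r^+$.

Let $0\le\zeta\le1$ be a cut-off function, supported in the interior of $J$ and equal to $1$ on the supports of all the $B_u$. We follow first the path $u\zeta\,(T(R)-\Rm)$ and then the path $\zeta\,(T(R+B_u)-\Rm)$, $u\in[0,1]$. We denote by $A_u$ a smooth parametrization of their concatenation. Condition \eqref{pinch} is convex, so it holds for all the tensors $\Rm+A_u$. The associated Jacobi operator equals $R$ along the first path, and $R+B_u$ along the second.

\smallskip
{\it Step 2: the deformation.}
Let $g_u=g+h$, where $A=A_u(t)$ and
\[
h_{00}=-A_{0i0j}x^ix^j,\qquad h_{0k}=-\tfrac23A_{0ikj}x^ix^j,\qquad h_{kl}=-\tfrac13A_{kilj}x^ix^j.
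\]
These are the quadratic terms of the usual expansion of a metric in Fermi coordinates. Since $h$ vanishes to second order on $\gamma$, the curvature tensor there changes by
\[
\tfrac12\big(\partial_b\partial_ch_{ad}+\partial_a\partial_dh_{bc}-\partial_b\partial_dh_{ac}-\partial_a\partial_ch_{bd}\big),
\]
which equals $A_{abcd}$ by the first Bianchi identity. So $g_u$ is a deformation along $\gamma$, with curvature tensor $\Rm+A_u$ on $\gamma$.

By Lemma \ref{cutoff}(i) and compactness, $\tilde g_k\in\cU$ for large $k$. By Lemma \ref{cutoff}(ii), the set $\Gamma(\cdot,\frac32Q)$ is unchanged. The geodesic $\gamma$ has become hyperbolic, and the metric is unchanged near the other elements of this set.
\end{proof}

\begin{proof}[Proof of Theorem \ref{sphere}]
We start from $g_*$, which has no closed geodesic of length at most $\pi$, and apply Proposition \ref{steppinched} finitely many times. We obtain a smooth metric $g$ with $\frac14-\eps<K<\frac94+\eps$, whose closed geodesics of length at most $\frac23L_N$ are all hyperbolic. Here $N$ is arbitrary and independent of $\eps$.

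The metric $3g$ satisfies $|K|\le1$. For large $N$, Theorem \ref{quant} gives a function $f$, arbitrarily small in $C^1$ and with $\|\nabla^2f\|_\infty\le C'N^{-1/3}$, such that all closed geodesics of $e^{2f}g$ are hyperbolic. The constant $C'$ depends only on $n$. If $N$ is large enough, the sectional curvature of $e^{2f}g$ lies between $\frac14-2\eps$ and $\frac94+2\eps$. Since $\eps$ is arbitrary, the proof is complete.
\end{proof}

\end{document}
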